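\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\title{A Weyl law for the conformal spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a compact Riemannian manifold $(M,g)$ of dimension $n\ge3$, let $\Lambda_k(M,[g])$ be the supremum of the $k$-th positive Laplace eigenvalue over all metrics of unit volume conformal to $g$. These numbers are known to have order $k^{2/n}$. We prove that $\Lambda_k(M,[g])/k^{2/n}$ converges, and that the limit depends only on $n$. More precisely, $\Lambda_k^{n/2}$ differs from its value on the round sphere by $O(k^{1-2/(3n)})$. On closed manifolds we also show that the gaps $\Lambda_{k+1}^{n/2}-\Lambda_k^{n/2}$ are bounded. For the minimal eigenvalues of the conformal Laplacian we obtain a Weyl law of the same kind, whose constant is given by the sharp Cwikel--Lieb--Rozenblum constant of $\R^n$.
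\end{abstract}

\maketitle

\section{Introduction}

For a closed connected Riemannian manifold $(M,g)$ of dimension $n\ge3$, two sequences of conformal invariants arise from optimizing eigenvalues over the conformal class $[g]$. The first belongs to the Laplacian, with eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$, and is called the \emph{conformal spectrum}:
\begin{equation}\label{Lam}
\Lambda_k(M,[g]):=\sup_{\tilde g\in[g]}\lambda_k(\tilde g)\,\vol(M,\tilde g)^{2/n}.
\end{equation}
The second belongs to the conformal Laplacian $L_g=-\Delta_g+\frac{n-2}{4(n-1)}R_g$, with eigenvalues $\mu_1\le\mu_2\le\cdots$. For those $k$ for which $\mu_k(g)>0$, one sets
\begin{equation}\label{Yam}
Y_k(M,[g]):=\inf_{\tilde g\in[g]}\mu_k(\tilde g)\,\vol(M,\tilde g)^{2/n}.
\end{equation}
These are the higher Yamabe invariants of Ammann and Humbert \cite{AH}.

Exact values are rare. On the round sphere, $\Lambda_1(\Sp^n)=n\vol(\Sp^n)^{2/n}$ by El Soufi and Ilias \cite{EI}, and $\Lambda_2(\Sp^n)=2^{2/n}\Lambda_1(\Sp^n)$ by Kim \cite{Kim}. The two-dimensional formula $\Lambda_k(\Sp^2)=8\pi k$ of Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP} has no known counterpart for $n\ge3$.

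The order of growth is understood. Korevaar \cite{Ko} proved that $\Lambda_k(M,[g])\le C([g])k^{2/n}$; see also Grigor'yan, Netrusov and Yau \cite{GNY}. Hassannezhad \cite{Ha} improved this to $C([g])+B_nk^{2/n}$, with a dimensional constant $B_n$. In the other direction, Colbois and El Soufi \cite{CE03} showed that
\begin{equation}\label{CE}
\Lambda_k(M,[g])\ge\Lambda_k(\Sp^n),\qquad
\Lambda_{k+1}(M,[g])^{n/2}-\Lambda_k(M,[g])^{n/2}\ge n^{n/2}\vol(\Sp^n).
\end{equation}
For the second sequence, Humbert, Petrides and Premoselli \cite{HPP} recently placed $\liminf Y_k(M,[g])/k^{2/n}$ between two dimensional constants. They related its value to Cwikel--Lieb--Rozenblum (CLR) inequalities on $M$ and to the existence of extremal metrics.

These bounds do not decide whether the normalized sequences converge, or whether their leading behavior depends on $M$ and $[g]$. Weyl's law for a fixed metric does not help, because nearly optimal metrics change with $k$ and may degenerate.

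The goal of this paper is to answer both questions. We show that there are positive finite constants $\sigma_n$ and $\tau_n$ such that, for every $(M,g)$,
$$
\lim_{k\to\infty}\frac{\Lambda_k(M,[g])}{k^{2/n}}=\sigma_n,\qquad
\lim_{k\to\infty}\frac{Y_k(M,[g])}{k^{2/n}}=\tau_n .
$$

The scheme is the one by which Borodachov, Hardin, Reznikov and Saff \cite{BHRS} found the asymptotics of Riesz polarization on manifolds. The self-similarity of the cube produces a limit, a suitable power of the optimal value is additive over pieces, and nearly isometric charts carry the constant to the manifold. Related schemes appear in \cite{CE14} for extremal eigenvalues of domains and in \cite{LMN} for the volume spectrum.

For the conformal spectrum the difficulty is the upper bound. A metric in $[g]$ can have any number of thin necks, so its counting function is not bounded in terms of its volume. The usual comparison of Dirichlet and Neumann conditions along a cut is therefore unavailable. We instead decouple the weight in the Dirichlet integral from the weight in the $L^2$ norm. A cut can then be repaired by raising the first weight alone, at a cost that is controlled for every metric in the class (Lemma~\ref{cut}). A variational argument shows that the decoupling does not change the supremum.

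The paper is organized as follows. Section~\ref{S2} presents special cases of the main result, with examples. Section~\ref{S3} contains the necessary definitions and the main result, Theorem~\ref{main}. Section~\ref{S4} states the corresponding result for $Y_k$. The remaining sections contain the proofs.

\section{Some special cases of the main result}\label{S2}

From now on $n\ge3$ and $q:=n/(n-2)$. In \eqref{Lam} we allow $M$ to have a smooth boundary, and then use Neumann eigenvalues. All manifolds are connected.

\begin{theorem}\label{weyl}
The limit
\begin{equation}\label{sigma}
\sigma_n:=\lim_{k\to\infty}\frac{\Lambda_k(\Sp^n)}{k^{2/n}}=\sup_{k\ge1}\frac{\Lambda_k(\Sp^n)}{k^{2/n}}
\end{equation}
exists and is positive and finite. More generally, for every compact Riemannian $n$-manifold $(M,g)$,
$$
\lim_{k\to\infty}\frac{\Lambda_k(M,[g])}{k^{2/n}}=\sigma_n .
$$
Furthermore, there is a constant $C=C(M,g)$ such that
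$$
\Lambda_k(M,[g])\le\sigma_nk^{2/n}\big(1+Ck^{-2/(3n)}\big),\qquad k\ge1 .
$$
\end{theorem}

Thus $\sigma_n$ is the best asymptotic constant in Korevaar's inequality, for every conformal class. The constant $C$ cannot be independent of $[g]$, because $\lambda_1\vol^{2/n}$ is unbounded over all metrics on a closed manifold of dimension at least three \cite{CD}. We do not determine the value of $\sigma_n$.

\begin{example}
Taking $k=1$ in \eqref{sigma}, and comparing with Weyl's law for a fixed metric, we get
$$
\sigma_n\ge\max\big\{n\vol(\Sp^n)^{2/n},\ 4\pi^2\vol(\mathbb B^n)^{-2/n}\big\},
$$
where $\mathbb B^n$ is the unit ball. For $n=3$ these numbers are about $21.9$ and $15.2$. In particular, $\sigma_3$ is not the classical Weyl constant.
\end{example}

\begin{example}
The infimum of $\Lambda_k(M,[g])$ over all conformal classes on a closed manifold was introduced, for $k=1$, by Friedlander and Nadirashvili \cite{FN}. It lies between $\Lambda_k(\Sp^n)$ and the value for any one class. Hence it too is asymptotic to $\sigma_nk^{2/n}$.
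\end{example}

We next introduce weights. For positive continuous functions $a$ and $b$ on $M$, let $0=\lambda_0(a,b)<\lambda_1(a,b)\le\cdots$ be the eigenvalues of $-\operatorname{div}(a\nabla u)=\lambda bu$, with the natural boundary condition. The metric $\rho^2g$ corresponds to $a=\rho^{n-2}$ and $b=\rho^n$.

\begin{theorem}\label{weighted}
For every compact Riemannian $n$-manifold $(M,g)$,
$$
\sup_{a,b}\ \frac{\lambda_k(a,b)\,\|b\|_{L^1(M)}}{\|a\|_{L^q(M)}}=\Lambda_k(M,[g])=(\sigma_n+o(1))\,k^{2/n}\quad\text{as }k\to\infty .
$$
\end{theorem}

An upper bound of order $k^{2/n}$ for this supremum is due to Colbois and El Soufi \cite{CE19}.

\section{Statement of the main result}\label{S3}

We first put the problem in a form that is additive over pieces of $M$. In the next definition $M$ may also be a compact Lipschitz domain in a Riemannian manifold, such as the cube $\Q:=[0,1]^n$. The \emph{index} of a quadratic form is the supremum of the dimensions of the subspaces on which it is negative definite. Integrals are taken with respect to the Riemannian measure $dv$.

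\begin{defin}
A \emph{pair} on $M$ is a couple $(a,b)$ of bounded nonnegative measurable functions. We denote by $N(a,b;M)$ the index of the form
$$
\E_{a,b}(u):=\int_M\big(a|\nabla u|^2-bu^2\big),\qquad u\in H^1(M).
$$
We further set
$$
G(a,b):=\frac n2\int_Mb-\frac{n-2}2\int_Ma^q
$$
and, for $k\ge0$,
$$
W_k(M):=\sup\{G(a,b):N(a,b;M)\le k\}.
$$
\end{defin}

For $\tilde g=\rho^2g$ and $(a,b)=(\rho^{n-2},\rho^n)$ we have $G(a,b)=\vol(M,\tilde g)$, and $N(a,b;M)\le k$ exactly when $\lambda_k(\tilde g)\ge1$. By scaling, for $k\ge1$,
\begin{equation}\label{trivial}
\Lambda_k(M,[g])^{n/2}=\sup\{\vol(M,\tilde g):\tilde g\in[g],\ \lambda_k(\tilde g)\ge1\}\le W_k(M).
\end{equation}

\begin{theorem}\label{main}
The limit
\begin{equation}\label{cube}
\lim_{k\to\infty}\frac{W_k(\Q)}k=\sup_{k\ge1}\frac{W_k(\Q)}k
\end{equation}
exists and is positive and finite. Let $(M,g)$ be a compact Riemannian $n$-manifold with smooth, possibly empty, boundary. Then there is a constant $C=C(M,g)$ such that for all $k\ge1$,
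\begin{gather}
\Lambda_k(M,[g])^{n/2}=W_k(M),\label{equal}\\
W_k(\Q)=W_k(\Sp^n)\le W_k(M),\label{lower}\\
W_k(M)\le W_k(\Sp^n)+Ck^{1-\frac2{3n}}.\label{upper}
\end{gather}
Moreover, there is a constant $C_n$, depending only on $n$, such that for closed $M$ and all sufficiently large $k$,
\begin{equation}\label{gap}
\Lambda_{k+1}(M,[g])^{n/2}-\Lambda_k(M,[g])^{n/2}\le C_n .
\end{equation}
\end{theorem}

Theorem~\ref{weyl} is an immediate consequence, with $\sigma_n^{n/2}$ equal to the limit \eqref{cube}. For Theorem~\ref{weighted}, apply \eqref{equal} and Lemma~\ref{basic}(d) below to the pair $(a,\lambda_k(a,b)b)$.

The new assertions are \eqref{upper} and \eqref{gap}. They are upper counterparts of the two inequalities in \eqref{CE}. Independent weights, and the maps into spheres that describe critical pairs, have been studied by Karpukhin and M\'etras \cite{KM}, Petrides \cite{Pe} and Vinokurov \cite{Vi}. The equality \eqref{equal} may be implicit in that theory, and we claim no priority for it. We give a direct proof.

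\section{Comparison with the conformal Laplacian}\label{S4}

For $0\le V\in L^{n/2}(\R^n)$, let $N(V)$ be the index of $\int(|\nabla u|^2-Vu^2)\,dx$ on compactly supported $H^1$ functions. The CLR inequality (see \cite{FLW}) states that
$$
N(V)\le\mathcal C_n\int_{\R^n}V^{n/2}\,dx
$$
for some finite $\mathcal C_n$. We take $\mathcal C_n$ to be the least such constant. Equivalently, $1/\mathcal C_n=\inf_{k\ge1}y_k/k$, where
$$
y_k:=\inf\Big\{\int_{\R^n}V^{n/2}\,dx:N(V)\ge k\Big\}.
$$

\begin{theorem}\label{yamabe}
Let $(M,g)$ be a closed Riemannian $n$-manifold. There is a constant $C=C(M,g)$ such that, whenever $\mu_k(g)>0$,
\begin{equation}\label{ytwo}
y_k-Ck^{1-\frac2{3n}}\le Y_k(M,[g])^{n/2}\le y_k .
\end{equation}
Consequently,
$$
\lim_{k\to\infty}\frac{Y_k(M,[g])}{k^{2/n}}=\tau_n:=\mathcal C_n^{-2/n}.
$$
\end{theorem}

In particular, the lower limit studied in \cite{HPP} is a limit, and it is the same for all conformal classes of dimension $n$. The right inequality in \eqref{ytwo} comes from the usual concentration of test functions (compare \cite{AH}). The left one is easier than \eqref{upper}, because here the conformal factor does not enter the gradient term.

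\section{Proofs}\label{S5}

In Section~\ref{S6} we prove \eqref{cube}, and in Section~\ref{S7} we prove \eqref{lower}. Section~\ref{S8} establishes \eqref{equal}. In Section~\ref{S9} we prove \eqref{gap} and then \eqref{upper}, which completes the proof of Theorem~\ref{main}. Theorem~\ref{yamabe} is proved in Section~\ref{S10}. The rest of this section collects preliminary results.

Constants denoted by $C_n$ depend only on $n$, while those denoted by $C$ may depend on $(M,g)$. Both may change from line to line. For an open set $D\subset M$, let $N_0(a,b;D)$ be the index of $\E_{a,b}$ on the functions in $H^1(M)$ that vanish almost everywhere outside $D$.

We use three facts of linear algebra. First, a form has index at most $k$ if and only if it is nonnegative on a subspace of codimension at most $k$. Indeed, it is nonnegative on the orthogonal complement, with respect to the form, of a maximal negative definite subspace. Second, it follows that the index of a sum of forms is at most the sum of their indices. Third, if $T$ is linear and $\E'(Tu)\le\E(u)$ for all $u$, then the index of $\E$ is at most that of $\E'$.

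\begin{lemma}\label{basic}
Let $(a,b)$ be a pair on $M$, and put $A:=\int_Ma^q$ and $B:=\int_Mb$.
\begin{enumerate}
\item[(a)] If $D_1,\dots,D_J$ are disjoint open sets, then $\sum_jN_0(a,b;D_j)\le N(a,b;M)$.
\item[(b)] $W_k(M)$ depends only on the conformal class of $g$.
\item[(c)] If $\Omega\subset M$ is a compact Lipschitz domain, then $W_k(\Omega)\le W_k(M)$.
\item[(d)] If $N(a,b;M)\le k$ and $A,B>0$, then
$$
\max_{t>0}G(ta,tb)=B^{n/2}A^{-(n-2)/2}\le W_k(M).
$$
At the maximum, $\int(ta)^q=\int tb=G(ta,tb)$.
\item[(e)] Suppose $(1+\ep)^{-1}g\le g'\le(1+\ep)g$ with $\ep\le1$, and let $\kappa:=(1+\ep)^n$. Computed in the metric $g'$, the pair $(\kappa a,\kappa^{-1}b)$ has index at most $N(a,b;M)$, and its value of $G$ is at least $G(a,b)-C_n\ep(A+B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), functions vanishing outside disjoint sets are orthogonal for $\E_{a,b}$. For (b), replacing $g$ by $\varphi^2g$ and $(a,b)$ by $(\varphi^{2-n}a,\varphi^{-n}b)$ leaves $\E_{a,b}$, $A$ and $B$ unchanged. For (c), extend pairs by zero and let $T$ be restriction to $\Omega$. In (d), multiplication by $t$ does not change the index, and the maximum is attained at $t^{q-1}=B/A$. In (e), the new form dominates the old one, and all densities change by factors $1+O(\ep)$.
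\end{proof}

Every compact manifold with boundary considered here is a domain in a closed Riemannian manifold. For closed $M$ we fix $r_0>0$ so small that normal coordinates are $2$-bi-Lipschitz on every ball of radius $10nr_0$. Below the scale $r_0$, covering numbers and overlaps of balls are then bounded in terms of $n$. We write $B(y,r)$ for an open geodesic ball and $d$ for the distance.

We shall use the following case of \cite[Theorem~1.1]{GNY}. If $\nu$ is a finite non-atomic Borel measure on $\R^n$ and $m\ge1$, then there are $m$ annuli $A_i=\{r_i\le|x-x_i|<R_i\}$, with $r_i\ge0$, such that $\nu(A_i)\ge c_n\nu(\R^n)/m$ and the annuli $2A_i=\{r_i/2\le|x-x_i|<2R_i\}$ are disjoint. Here $c_n>0$ depends only on $n$. The next lemma is its standard application to eigenvalues.

\begin{lemma}\label{kor}
Let $M$ be closed, $r\le r_0$ and $m\ge1$. If a pair $(a,b)$ satisfies
$$
\int_{B(y,r)}b>C_nm^{2/n}\Big(\int_{B(y,2r)}a^q\Big)^{1/q}
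$$
with a sufficiently large $C_n$, then $N_0(a,b;B(y,2r))\ge m$.
\end{lemma}

\begin{proof}
Let $B$ and $A$ denote the integrals on the left and on the right. In normal coordinates, choose $2m$ annuli for the restriction of $b\,dv$ to $B(y,r)$. At least $m$ of them satisfy $\int_{2A_i\cap B(y,2r)}a^q\le A/m$.

For each of these, take the piecewise linear radial cutoff equal to $1$ on $A_i$ and to $0$ outside $2A_i$. Multiply it by the corresponding cutoff between $B(y,r)$ and $B(y,2r)$. The resulting functions $u_i$ vanish outside disjoint sets and satisfy $\int|\nabla u_i|^n\le C_n$. Since $1/q+2/n=1$, H\"older's inequality gives $\int a|\nabla u_i|^2\le C_n(A/m)^{1/q}$, whereas $\int bu_i^2\ge c_nB/(2m)$. Hence $\E_{a,b}(u_i)<0$ for each $i$.
\end{proof}

\begin{corollary}\label{finite}
We have $W_0(M)=0$ and $W_k(M)\le Ck$ for $k\ge1$.
\end{corollary}

\begin{proof}
If $N(a,b;M)=0$, then testing with a constant gives $b=0$. For the second claim we may assume, by Lemma~\ref{basic}(c), that $M$ is closed. Cover it by finitely many balls of radius $r_0$. If $N(a,b;M)\le k$, then Lemma~\ref{kor} with $m=k+1$ gives $B\le Ck^{2/n}A^{1/q}$, in the notation of Lemma~\ref{basic}. Part (d) of that lemma now gives $G(a,b)\le Ck$.
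\end{proof}

The cuts will be chosen by carving $M$ with balls of random radius, a device familiar from the theory of random metric partitions (see \cite{LN}).

\begin{lemma}\label{partition}
Let $M$ be closed, let $0<t\le\ell\le r_0$, and let $\nu$ be a finite Borel measure on $M$. There are points $y_j$, disjoint open sets $D_j\subset B(y_j,2\ell)$, and a closed nowhere dense set $Z$ with the following properties.
\begin{enumerate}
\item[(a)] $Z$ contains $M\setminus\bigcup_jD_j$ and every $\partial D_j$.
\item[(b)] Each point of $M$ lies in at most $C_n$ of the balls $B(y_j,4\ell)$.
\item[(c)] The set $S:=\{x:\dist(x,Z)\le t\}$ satisfies
$$
\nu(S)\le C_n\frac t\ell\,\nu(M),\qquad\vol(S)\le C_n\frac t\ell\vol(M).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_J$ be a maximal $\ell$-separated set. Then (b) holds, and the balls $B(y_j,\ell)$ cover $M$. For $R\in[\ell,2\ell]$, let $Z$ be the union of the spheres $\{d(\cdot,y_j)=R\}$, and put
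$$
D_j:=\{x:d(x,y_j)<R\ \text{ and }\ d(x,y_i)>R\text{ for all }i<j\}.
$$
Then (a) holds. If $x\in S$, then $|d(x,y_j)-R|\le t$ for some $j$, and such a $j$ has $d(x,y_j)\le3\ell$. By (b), for $R$ uniformly distributed, a fixed $x$ lies in $S$ with probability at most $C_nt/\ell$. Fubini's theorem and Markov's inequality give an $R$ for which both estimates in (c) hold.
\end{proof}

\section{Proof of equality \eqref{cube}}\label{S6}

We claim that
\begin{equation}\label{super}
W_{k+l}(\Q)\ge W_k(\Q)+W_l(\Q),\qquad k,l\ge0 .
\end{equation}
Take two pairs on $\Q$, of index at most $k$ and $l$. By the rule in the proof of Lemma~\ref{basic}(b), move them to two cubes of side $1/2$ in $\Q$ with disjoint interiors. This changes neither their indices nor their values of $G$. Extend them by zero and add them. The values of $G$ add, and the index of the sum is at most $k+l$. This proves \eqref{super}.

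Fix $k_0\ge1$. By \eqref{super}, $W_k(\Q)\ge\lfloor k/k_0\rfloor W_{k_0}(\Q)$, and so
$$
\liminf_{k\to\infty}\frac{W_k(\Q)}k\ge\frac{W_{k_0}(\Q)}{k_0}.
$$
Thus the limit in \eqref{cube} exists and equals the supremum. It is finite by Corollary~\ref{finite}. The constant pair $(1,\pi^2)$ on $\Q$ has index one, so $W_1(\Q)\ge\pi^n>0$ by Lemma~\ref{basic}(d).\qed

\section{An estimate of $W_k(M)$ from below}\label{S7}

The two lemmas of this section prove \eqref{lower}.

\begin{lemma}\label{below}
For every $k$ we have $W_k(M)\ge W_k(\Q)$.
\end{lemma}

\begin{proof}
Let $(a,b)$ be a pair on $\Q$ of index at most $k$. Rescale it to a cube of side $\ell$ in normal coordinates around an interior point of $M$. The rescaling preserves $\int a^q$ and $\int b$. On this cube, $g$ agrees with the Euclidean metric up to a factor $1+O(\ell^2)$. By Lemma~\ref{basic}(e) and (c), $W_k(M)\ge G(a,b)-O(\ell^2)$. Let $\ell\to0$.
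\end{proof}

\begin{lemma}\label{sphere}
For every $k$ we have $W_k(\Sp^n)\le W_k(\Q)$.
\end{lemma}

\begin{proof}
Let $(a,b)$ be a pair on $\Sp^n$ of index at most $k$. Fix a point $x_0$, and for small $\ep>0$ put
$$
\Omega_\ep:=\Sp^n\setminus B(x_0,\ep),\qquad R_\ep:=B(x_0,2\ep)\setminus B(x_0,\ep).
$$
There is a linear extension operator $T:H^1(\Omega_\ep)\to H^1(\Sp^n)$ such that
$$
\int_{B(x_0,\ep)}|\nabla Tu|^2\le C_n\int_{R_\ep}|\nabla u|^2 .
$$
To construct it, rescale $R_\ep$ to a fixed annulus, subtract the mean of $u$ there, extend, and add the mean back. The estimate follows from Poincar\'e's inequality on the annulus.

On $\Omega_\ep$ put $a_\ep:=a+C_n\|a\|_\infty\one_{R_\ep}$ and $b_\ep:=b$. Then $\E_{a,b}(Tu)\le\E_{a_\ep,b_\ep}(u)$, so $N(a_\ep,b_\ep;\Omega_\ep)\le k$. Stereographic projection maps $\Omega_\ep$ conformally onto a Euclidean ball, which lies in a cube. Hence $G(a_\ep,b_\ep)\le W_k(\Q)$ by Lemma~\ref{basic}(b) and (c). Finally, $G(a_\ep,b_\ep)\to G(a,b)$ as $\ep\to0$.
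\end{proof}

\section{Conformality of optimal pairs}\label{S8}

In this section we prove \eqref{equal}. We maximize $G$ under pointwise bounds on the weights, as is done for densities on surfaces in \cite{NS}, and show that the maximizer is almost a conformal metric. Fix $k\ge1$ and write $W:=W_k(M)$. By \eqref{trivial} and Corollary~\ref{finite}, $0<W<\infty$.

For $0<\delta<T$, let $\mathcal K_{\delta,T}$ be the convex set of pairs with $\delta\le a\le T$ and $0\le b\le T^q$. It is weak-star compact in $L^\infty\times L^\infty$, and $G$ is weak-star upper semicontinuous on it, because $a\mapsto a^q$ is convex. The condition $N(a,b;M)\le k$ is weak-star closed, since negative definiteness on a fixed finite-dimensional subspace is an open condition. Therefore $G$ attains its maximum among the pairs in $\mathcal K_{\delta,T}$ of index at most $k$.

\begin{lemma}\label{EL}
If $(a,b)$ is such a maximizer and $\int b>0$, then $a^q\le b+\delta^q$ almost everywhere.
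\end{lemma}

\begin{proof}
Since $a\ge\delta$, the form $\E:=\E_{a,b}$ is a compact perturbation of a coercive form. Thus there is an $\E$-orthogonal decomposition $H^1(M)=E_-\oplus E_0\oplus E_+$. Here $\dim E_-=N(a,b;M)$, the space $E_0$ is the finite-dimensional kernel of $\E$, and $\E$ is coercive on $E_+$.

Call $(\alpha,\beta)$ \emph{admissible} if $(a+\alpha,b+\beta)\in\mathcal K_{\delta,T}$, and write $\E'(u):=\int(\alpha|\nabla u|^2-\beta u^2)$. Suppose that $\E'$ is positive definite on $E_0$. For $u=u_0+u_+\in E_0\oplus E_+$ and small $t>0$,
$$
(\E+t\E')(u)\ge c\|u_+\|^2+ct\|u_0\|^2-C't\big(\|u_0\|\,\|u_+\|+\|u_+\|^2\big)\ge0,
$$
with $H^1$ norms and constants $c,C'>0$ independent of $t$. So $(a+t\alpha,b+t\beta)$ has index at most $k$. By maximality, the derivative of $G$ in this direction, namely $\frac n2\int(\beta-a^{q-1}\alpha)$, is not positive.

Consequently, the convex set
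$$
\Big\{\Big(\int(\beta-a^{q-1}\alpha),\ \E'|_{E_0}\Big):(\alpha,\beta)\text{ admissible}\Big\}
$$
does not meet the open cone of couples consisting of a positive number and a positive definite form on $E_0$. We separate the two by a hyperplane. This gives $\tau\ge0$ and $u_1,\dots,u_m\in E_0$, not all zero, such that with $w:=\sum u_i^2$ and $e:=\sum|\nabla u_i|^2$,
\begin{equation}\label{var}
\int\big[\beta(\tau-w)+\alpha(e-\tau a^{q-1})\big]\le0\quad\text{for all admissible }(\alpha,\beta).
\end{equation}
Suppose that $\tau=0$. The choice $(\alpha,\beta)=(0,-b)$ gives $\int bw=0$. Since $u_i\in E_0$, we get $\int ae=\int bw=0$. Then the $u_i$ are constants, and they vanish because $\int b>0$. This is a contradiction, so we may normalize $\tau=1$.

Admissible variations remain admissible when multiplied by indicator functions. Hence \eqref{var} implies, almost everywhere,
\begin{equation}\label{point}
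e\ge a^{q-1}\ \text{ where }a>\delta,\qquad w\ge1\ \text{ where }b<T^q,\qquad w\le1\ \text{ where }b>0 .
\end{equation}

Each $u_i$ is a weak solution of $-\operatorname{div}(a\nabla u_i)=bu_i$ with the natural boundary condition, and so it is bounded by Moser iteration. Testing the equation with $u_i\varphi$ and summing over $i$, we obtain
\begin{equation}\label{weq}
\frac12\int a\,\nabla w\cdot\nabla\varphi=\int(bw-ae)\varphi,\qquad\varphi\in H^1(M)\cap L^\infty(M).
\end{equation}
Take $\varphi=(w-1)_+$. By \eqref{point}, $b\varphi=0$, so the right side is not positive. The left side equals $\frac12\int a|\nabla\varphi|^2$. Thus $\varphi$ is constant. It vanishes where $b>0$, and therefore $w\le1$ almost everywhere.

Next take $\varphi=\psi\theta_s$, where $\psi\ge0$ is smooth and $\theta_s:=(1-(1-w)/s)_+$ for $s>0$. Since $\nabla w\cdot\nabla\theta_s\ge0$, equation \eqref{weq} gives
$$
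\int(bw-ae)\psi\theta_s\ge\frac12\int a\theta_s\nabla w\cdot\nabla\psi .
$$
As $s\to0$, $\theta_s$ tends to the indicator function of $\{w=1\}$, and $\nabla w=0$ almost everywhere on this set. Thus $\int_{\{w=1\}}(b-ae)\psi\ge0$ for every such $\psi$. It follows that $b\ge ae$ almost everywhere on $\{w=1\}$.

Now consider a point outside the exceptional null sets. If $a=\delta$ or $b=T^q$, the assertion is clear. Otherwise $w=1$ and $b\ge ae\ge a^q$, by \eqref{point}.
\end{proof}

\begin{proof}[Proof of \eqref{equal}]
Let $0<\ep<W/2$, and choose a pair of index at most $k$ with $G>W-\ep$. Adding a small constant to its first weight does not raise the index. So we may assume that it lies in $\mathcal K_{\delta,T}$ for some fixed $T$ and all small $\delta$. Let $(a,b)$ be a maximizer in $\mathcal K_{\delta,T}$, and put $A:=\int a^q$ and $B:=\int b$. Then $G(a,b)>W-\ep$, and in particular $B\ge W/n$.

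We first estimate $A$. With $x:=B/A$, Lemma~\ref{basic}(d) gives
$$
Ax^{n/2}\le W,\qquad A\big(1+\tfrac n2(x-1)\big)=G(a,b)>W-\ep .
$$
Hence $f(x):=x^{-n/2}(1+\frac n2(x-1))>1-\ep/W$. The function $f$ increases on $(0,1]$, decreases on $[1,\infty)$, and has $f(1)=1$. So $x\to1$ as $\ep\to0$, and
\begin{equation}\label{Abound}
A\ge W-o(1)\quad\text{as }\ep\to0,\text{ uniformly in }\delta\text{ and }T .
\end{equation}

Since $\E_{a,b}(1)<0$, there is a maximal negative definite subspace containing the constants. Let $F$ be its $\E_{a,b}$-orthogonal complement. Then $F$ is closed and has codimension at most $k$. Every $u\in F$ satisfies $\E_{a,b}(u)\ge0$ and $\int bu=0$. If $\bar u$ is the mean of such a function, then
$$
B|\bar u|=\Big|\int b(\bar u-u)\Big|\le T^q\|u-\bar u\|_{L^1}.
$$
Poincar\'e's inequality therefore gives $\int u^2\le K\int|\nabla u|^2$ on $F$, with $K$ independent of $\delta$. By Lemma~\ref{EL} and the bound $a\ge\delta$,
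\begin{equation}\label{onF}
\int a^qu^2\le\int bu^2+\delta^q\int u^2\le(1+K\delta^{q-1})\int a|\nabla u|^2,\qquad u\in F .
\end{equation}

Choose smooth functions $a_i$ with $\delta\le a_i\le T$ and $a_i\to a$ almost everywhere, and put $g_i:=a_i^{2/(n-2)}g$. Then $\vol(M,g_i)\to A$. Passing to a subsequence, we may assume that the bounded sequence $\lambda_k(g_i)$ has a limit $\lambda$. The span of the first $k+1$ eigenfunctions of $g_i$ contains a function $v_i\in F$ with $\int v_i^2=1$, and
$$
\int a_i|\nabla v_i|^2\le\lambda_k(g_i)\int a_i^qv_i^2 .
$$
A subsequence of $v_i$ converges weakly in $H^1$ and strongly in $L^2$ to some $v\in F\setminus\{0\}$. Along it, $\sqrt{a_i}\,\nabla v_i$ converges weakly to $\sqrt a\,\nabla v$ in $L^2$. Hence $\int a|\nabla v|^2\le\lambda\int a^qv^2$, and \eqref{onF} gives $\lambda\ge(1+K\delta^{q-1})^{-1}$. Thus
$$
\Lambda_k(M,[g])^{n/2}\ge(1+K\delta^{q-1})^{-n/2}A .
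$$
Let $\delta\to0$ and then $\ep\to0$. Since $q>1$, \eqref{Abound} yields $\Lambda_k(M,[g])^{n/2}\ge W$. The reverse inequality is \eqref{trivial}.
\end{proof}

\section{An estimate of $W_k(M)$ from above}\label{S9}

The following lemma replaces a Dirichlet condition by no boundary condition at all. Its essential feature is that the constants do not depend on the weights.

\begin{lemma}\label{cut}
Let $M$ be closed, let $(a,b)$ be a pair on $M$, let $D\ne M$ be open, and let $0<h\le r_0$. Put
$$
\Sigma:=\{x\in D:\dist(x,M\setminus D)\le h\},\qquad\Sigma':=\{x:\dist(x,\Sigma)\le h\}.
$$
There is a pair $(a',b')$ that equals $(a\one_D,b\one_D)$ outside $\Sigma'$ and satisfies
\begin{gather}
\int_{\Sigma'}\big((a')^q+b'\big)\le C_n\int_{\Sigma'}(a^q+b),\label{cut1}\\
N(a',b';M)\le N_0(a,b;D)+C_nh^{-n}\vol(\Sigma').\label{cut2}
\end{gather}
\end{lemma}

\begin{proof}
Take a maximal $h$-separated set $x_1,\dots,x_m$ in $\Sigma$, and put $B_i:=B(x_i,h)$. These balls cover $\Sigma$, lie in $\Sigma'$, and have overlap at most $C_n$. Also $m\le C_nh^{-n}\vol(\Sigma')$.

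Let $F\subset H^1(M)$ consist of the functions whose mean over each $B_i$ is zero, the mean being taken in normal coordinates at $x_i$. This subspace has codimension at most $m$. For $u\in F$, the potential estimate \cite[Lemma~7.16]{GT} gives
$$
|u(x)|\le C_n\int_{B_i}|\nabla u(z)|\,d(x,z)^{1-n}\,dv(z)\quad\text{for a.e. }x\in B_i .
$$
We have
\begin{equation}\label{schur}
\int_{B_i}d(x,z)^{1-n}\,dv(z)\le C_nh,\qquad x\in B_i .
\end{equation}
By the Cauchy--Schwarz inequality, it follows that
$$
u(x)^2\le C_nh\int_{B_i}|\nabla u(z)|^2d(x,z)^{1-n}\,dv(z).
$$
Multiplying by $a(x)$ and integrating over $B_i$, we obtain
\begin{equation}\label{poinc}
\frac1{h^2}\int_{B_i}au^2\le\int a_i|\nabla u|^2,\qquad
a_i(z):=\frac{C_n}h\,\one_{B_i}(z)\int_{B_i}a(x)\,d(x,z)^{1-n}\,dv(x).
\end{equation}
By \eqref{schur} and Schur's test, $a_i$ is bounded and $\int a_i^q\le C_n\int_{B_i}a^q$. Define
$$
a':=a\one_D+a\one_\Sigma+2\sum_ia_i,\qquad b':=b\one_{D\setminus\Sigma}.
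$$
The bounded overlap of the balls gives \eqref{cut1}.

Let $\chi:=\min\{1,\dist(\cdot,M\setminus D)/h\}$. It vanishes outside $D$ and equals $1$ on $D\setminus\Sigma$. On $\Sigma$ we have $|\nabla(\chi u)|^2\le2|\nabla u|^2+2h^{-2}u^2$. Hence \eqref{poinc} implies
$$
\E_{a,b}(\chi u)\le\E_{a',b'}(u),\qquad u\in F .
$$
So the index of $\E_{a',b'}$ on $F$ is at most $N_0(a,b;D)$, and \eqref{cut2} follows.
\end{proof}

Note that \eqref{cut1} implies
\begin{equation}\label{cut3}
G(a',b')\ge G(a\one_D,b\one_D)-C_n\int_{\Sigma'}(a^q+b).
\end{equation}

Our first application removes one eigenvalue at a bounded cost.

\begin{lemma}\label{gaplemma}
If $M$ is closed, then $W_{k+1}(M)\le\max\{C,\ W_k(M)+C_n\}$ for all $k\ge0$.
\end{lemma}

\begin{proof}
Let $\tilde g=\rho^2g$ satisfy $\lambda_{k+1}(\tilde g)\ge1$. Put $(a,b):=(\rho^{n-2},\rho^n)$ and $\nu:=\rho^n\,dv$. Then $N(a,b;M)\le k+1$. By \eqref{trivial} and \eqref{equal}, it suffices to bound $\nu(M)$.

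Let $\Theta>0$ be a dimensional constant, to be chosen below, and suppose that $J$ balls of radius $r_0$ cover $M$. If $\nu(M)\le J\Theta$, we are done. Otherwise, by continuity, there is an $r\le r_0$ with $\max_z\nu(B(z,r))=\Theta$. Let the maximum be attained at $y$. A covering by balls of radius $r$ shows that $\nu(B(y,5r))\le C_n\Theta$.

Apply Lemma~\ref{cut} with $h=r$ and $D=M\setminus\overline{B(y,2r)}$. Here $\Sigma'\subset B(y,5r)$, so the last term in \eqref{cut2} is at most an integer $m_n$ that depends only on $n$.

Since $a^q=b$, Lemma~\ref{kor} gives $N_0(a,b;B(y,2r))\ge m$ whenever $\Theta>C_nm^{2/n}\Theta^{1/q}$. We choose $\Theta$ so large that this holds for $m=m_n+1$. By Lemma~\ref{basic}(a), $N_0(a,b;D)\le k-m_n$, and therefore $N(a',b';M)\le k$. Finally, \eqref{cut3} gives
$$
W_k(M)\ge G(a',b')\ge\nu(M)-C_n\Theta .\qedhere
$$
\end{proof}

By \eqref{cube} and \eqref{lower}, $W_k(M)\to\infty$, so Lemma~\ref{gaplemma} and \eqref{equal} prove \eqref{gap}. Applied to the round sphere, the lemma also gives
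\begin{equation}\label{spheregap}
W_{k+m}(\Sp^n)\le W_k(\Sp^n)+C_nm,\qquad k,m\ge0 .
\end{equation}

\begin{proof}[Proof of \eqref{upper}]
By Lemma~\ref{basic}(c) we may assume that $M$ is closed, and by Corollary~\ref{finite} that $k$ is large. Put
\begin{equation}\label{scales}
h:=k^{-1/n},\qquad\ell:=h^{1/3},\qquad\eta:=\frac h\ell=\ell^2=k^{-2/(3n)}.
\end{equation}
Let $(a,b)$ be a pair of index at most $k$ with $G(a,b)>0$. By Lemma~\ref{basic}(d), after a rescaling that does not decrease $G$, we have $\int a^q=\int b=G(a,b)$. The measure $\nu:=(a^q+b)\,dv$ then has total mass at most $Ck$, by Corollary~\ref{finite}. Lemma~\ref{partition} with $t=2h$ gives sets $D_j$ and $S$ with
$$
\nu(S)\le C\eta k,\qquad\vol(S)\le C\eta .
$$

Apply Lemma~\ref{cut} to each nonempty $D_j$. Denote the resulting pairs by $(a_j,b_j)$, their indices by $k_j$, and the exceptional sets by $\Sigma_j'$. Since $\partial D_j\subset Z$, we have $\Sigma_j'\subset S\cap B(y_j,3\ell)$. In particular, the sets $\Sigma_j'$ have overlap at most $C_n$. By \eqref{cut2} and Lemma~\ref{basic}(a),
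\begin{equation}\label{sumk}
\sum_jk_j\le k+C_nh^{-n}\vol(S)\le k+C\eta k .
\end{equation}
The sets $D_j$ cover $M\setminus S$. Hence \eqref{cut3} and \eqref{cut1} give
\begin{equation}\label{sumG}
\sum_jG(a_j,b_j)\ge G(a,b)-C\eta k,\qquad\sum_j\int(a_j^q+b_j)\le Ck .
\end{equation}

The pair $(a_j,b_j)$ vanishes outside the cube $Q_j:=[-3\ell,3\ell]^n$ in normal coordinates at $y_j$. Functions in $H^1(Q_j)$ extend linearly to $M$, so $N(a_j,b_j;Q_j)\le k_j$. On $Q_j$, the metric $g$ is Euclidean up to a factor $1+C\ell^2$. By Lemma~\ref{basic}(e) and (b),
$$
G(a_j,b_j)\le W_{k_j}(\Q)+C\ell^2\int(a_j^q+b_j).
$$
We sum over $j$ and use \eqref{sumG}, \eqref{super} and \eqref{sumk}. This gives
$$
G(a,b)\le W_{k+m}(\Q)+C\eta k\qquad\text{for some integer }0\le m\le C\eta k .
$$
By \eqref{lower} and \eqref{spheregap}, the right side is at most $W_k(\Sp^n)+C\eta k$. Taking the supremum over $(a,b)$ proves \eqref{upper}, and with it Theorem~\ref{main}.
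\end{proof}

\section{Proof of Theorem~\ref{yamabe}}\label{S10}

The sequence $y_k$ is nondecreasing, and $y_0=0$. It is also subadditive. Indeed, given two potentials with their spaces of test functions, restrict each potential to a ball containing the supports of those functions, and translate the balls apart. Hence $y_k\le ky_1$ and, as in Section~\ref{S6}, $y_k/k\to\inf_ky_k/k=1/\mathcal C_n$. It remains to prove \eqref{ytwo}.

Write $\tilde g=Vg$ with $V$ smooth and positive. By conformal covariance, the numbers $\mu_k(\tilde g)$ are the eigenvalues of $L_gu=\mu Vu$, and $\vol(M,\tilde g)=\int V^{n/2}$. In particular, $\mu_k(\tilde g)<1$ exactly when the form of $L_g-V$ has index at least $k$.

For the right inequality, let $V_0$ be a potential on $\R^n$ whose form is negative definite on a $k$-dimensional space $E$ of compactly supported functions. By approximation in $L^{n/2}$, we may take $V_0$ smooth and compactly supported. In normal coordinates on $M$, put $V_t(x):=t^{-2}V_0(x/t)+t$, and let $V_t:=t$ elsewhere. For $u\in E$, the form of $L_g-V_t$ at $u(\cdot/t)$, divided by $t^{n-2}$, tends to $\int(|\nabla u|^2-V_0u^2)\,dx$ as $t\to0$. Thus $\mu_k(V_tg)<1$ for small $t$. Since $\int_MV_t^{n/2}\to\int_{\R^n}V_0^{n/2}\,dx$, we obtain $Y_k(M,[g])^{n/2}\le y_k$.

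For the left inequality we may assume that $k$ is large. In view of the inequality just proved, it suffices to consider $V>0$ such that $L_g-V$ has index at least $k$ and $I:=\int V^{n/2}\le y_k+1\le Ck$, and to show that $y_k\le I+C\eta k$. Here $h$, $\ell$ and $\eta$ are as in \eqref{scales}.

Let $C_0:=\|R_g\|_\infty$ and $\nu:=(V+C_0)^{n/2}\,dv$. By Minkowski's inequality,
$$
\nu(M)\le(I^{2/n}+C)^{n/2}\le I+Ck^{1-2/n}.
$$
Apply Lemma~\ref{partition} with $t=2h$, and define
$$
\zeta_j:=\big(1-\dist(\cdot,D_j)/h\big)_+,\qquad\chi_j:=\zeta_j\Big(\sum_i\zeta_i^2\Big)^{-1/2},\qquad U_j:=\{\zeta_j>0\}.
$$
The union of the $D_j$ is dense, so $\sum_i\zeta_i^2\ge1$ and $\sum_j\chi_j^2=1$. The sets $U_j\subset B(y_j,3\ell)$ have overlap at most $C_n$. Outside $S$ each point lies in exactly one $U_j$, and the $\chi_j$ are locally constant. Therefore $\sum_j|\nabla\chi_j|^2\le C_nh^{-2}\one_S$. With $V':=V+C_0+C_nh^{-2}\one_S$, the IMS localization formula gives
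$$
\int\Big(|\nabla u|^2+\tfrac{n-2}{4(n-1)}R_gu^2-Vu^2\Big)\ge\sum_j\int\big(|\nabla(\chi_ju)|^2-V'(\chi_ju)^2\big).
$$
Hence $k\le\sum_jk_j$, where $k_j:=N_0(1,V';U_j)$.

In normal coordinates at $y_j$ we have $k_j\le N\big((1+C\ell^2)V'\one_{U_j}\big)$, and so
$$
y_{k_j}\le(1+C\ell^2)\int_{U_j}(V')^{n/2}.
$$
By monotonicity and subadditivity,
$$
y_k\le\sum_jy_{k_j}\le(1+C\ell^2)\big(\nu(M)+C\nu(S)+Ch^{-n}\vol(S)\big)\le I+C\eta k .
$$
This proves \eqref{ytwo}.\qed

\end{document}
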